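# The curvature blow-up rate of a closed three-dimensional Ricci flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that at the first singular time $T$ of any Ricci flow on a closed 3-manifold, $\max R\sim \mathcal R\,(T-t)^{-2+2/k}$ for an integer $k\ge2$ and a constant $\mathcal R>0$. If $k\geq 3$, the flow rescaled by this explicit factor about a fixed point converges to the Bryant soliton. Unless the whole manifold collapses as a tube, the singular set shrinks to finitely many points. No symmetry or genericity is assumed.

## 1. Introduction

Let $g(t)$, $t\in[0,T)$, be a Ricci flow on a closed connected 3-manifold $M$, with $T<\infty$ maximal.

**Previous results.** Ding [D] proved that at a degenerate, that is Type II, singularity, some sequence of rescalings converges to a steady soliton. Brendle [Br], building on Perelman [P], showed that every blow-up limit is a quotient of the sphere or cylinder, or the Bryant soliton. These theorems do not determine the scale at which the soliton forms.

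Gu and Zhu [GZ] proved that Type II singularities exist. Angenent, Isenberg and Knopf [AIK] constructed rotationally symmetric examples with blow-up rate $(T-t)^{-2+2/k}$ for each integer $k\ge3$. They asked whether compact solutions can have other rates. Under rotational symmetry, Buttsworth, Hallgren and Zhang [BHZ] proved the upper bound $C(T-t)^{-2}$, and Mahmoudian [Ma] studied the possible neck profiles under a Type I assumption.

Without symmetry, Fang and Li [FL1, FL2] proved strong uniqueness of cylindrical tangent flows, rectifiability of the cylindrical singular set, and Perelman's bounded diameter conjecture. Bamler and Lai [BL] developed a general asymptotic analysis of flows near cylinders.

**The new result.** Let $\Sigma=\{q\in M:\limsup_{t\to T}R(q,t)=\infty\}$.

**Theorem.**

**(A)** *There are an integer $k\ge2$ and a number $\mathcal R\in(0,\infty)$ such that*
$$\lim_{t\to T}\,(T-t)^{2-2/k}\max_M R(\cdot,t)=\mathcal R .$$

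**(B)** *We have $k\ge3$ if and only if $(T-t)R(q,t)$ is unbounded for some fixed $q\in M$. For every such $q$ there are an integer $k_q\in[3,k]$ and $\mathcal R_q>0$ such that*
$$\big(M,\ (T-t)^{-2+2/k_q}g(t),\ q\big)$$
*converges smoothly as $t\to T$ to the Bryant soliton with tip scalar curvature $\mathcal R_q$, based at its tip. Only finitely many pairs $(k_q,\mathcal R_q)$ occur, and $(k,\mathcal R)$ is one of them.*

**(C)** *Either $(T-t)R\to1$ uniformly on $M$, or there are finitely many points $p_i$ and a constant $C$ such that*
$$\Sigma\subset\bigcup_i B_{g(t)}\big(p_i,\,C(T-t)^{1/k}\big)\quad\text{for all $t$ near $T$.}$$

Part (A) answers the question of [AIK] in dimension three, and by their examples the list of rates is sharp. In particular, no rate lies strictly between $(T-t)^{-1}$ and $(T-t)^{-4/3}$, and the rate $(T-t)^{-2}$ is never reached. To my knowledge, no polynomial upper bound was known without symmetry. Compactness is necessary, by the examples of Wu [W]. Part (C) improves rectifiability to finiteness at the first singular time in dimension three.

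**Method.** On a neck, $t+1/R$ predicts the local singular time. We show that at a degenerate neck it differs from $T$ by approximately $c_*x^k$, where $x$ is the axial coordinate. The main difficulty is to exclude vanishing to infinite order. We do this in Section 5 by continuing the flow holomorphically in $x$ and applying Hadamard's three circles theorem.

Several tools are borrowed. The mode analysis of Section 4 is a discrete argument of Merle–Zaag type [MZ]; compare [Br, BL]. Local DeTurck gauges on necks are also used in [BL]. The holomorphic continuation uses Angenent's parameter trick [An]. Reading the tip curvature from the slope of the neck goes back to [AIK, Br].

## 2. Preliminaries and reduction to a local statement

Translate time so that $T=0$, and put $\tau=-t$. "Late" means sufficiently close to $0$, and $B_t$ denotes a $g(t)$-ball. Where $R>0$, define
$$\rho=\frac1R,\qquad \phi=\frac12-\frac{|\mathrm{Ric}|^2}{R^2},\qquad E=\big(R|\nabla\rho|^2+\phi^2\big)^{1/2}.$$
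The quantities $\partial_t\rho$, $\phi$ and $E$ are scale invariant. On the shrinking cylinder they equal $-1$, $0$ and $0$.

We use the following known results.

**(K1)** [P, §§11–12], [Br]. Either the flow shrinks to a round point, or the following holds. If $R(q_i,t_i)\to\infty$, a subsequence of the flows rescaled by $R(q_i,t_i)$ at $(q_i,t_i)$ converges smoothly on $(-\infty,0]$. The limit is the shrinking cylinder, a $\mathbb Z_2$-quotient of it containing an embedded $\mathbb{RP}^2$, or the Bryant soliton.

**(K2)** [Bry]. The Bryant soliton has positive sectional curvature, so $\phi>0$, and $R$ is maximal at the tip. The tip is stationary. Every other point moves towards the tip, and moves to infinity backward in time. We have $\partial_t\rho=0$ at the tip and $\partial_t\rho<0$ elsewhere. The radius $\mathfrak r$ of the spheres of symmetry satisfies
$$|\nabla\mathfrak r|^2=R_{\rm tip}^{-1}\mathfrak r^{-2}+O(\mathfrak r^{-4}),$$
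and this expansion may be differentiated. Hence at infinity $\partial_t\rho\to-1$, $|\nabla\rho|^2\to1/R_{\rm tip}$, and $E\to0$ with negative radial derivative.

**(K3)** [H, §10]. If $Ra_1,Ra_2,Ra_3$ are the Ricci eigenvalues, then
$$\partial_t\phi\ge\Delta\phi+2\langle\nabla\log R,\nabla\phi\rangle+4R\sum_{\rm cyc}a_1^2(a_1-a_2)(a_1-a_3).$$
Near $(a_1,a_2,a_3)=(0,\frac12,\frac12)$ the sum is at least $c\,(a_1^2+(a_2-a_3)^2)$, while $\phi=a_1-\frac32a_1^2-\frac12(a_2-a_3)^2$. So on necks the last term is at least $cR\phi^2$.

**(K4)** By Hamilton–Ivey pinching and [P, Lemma 8.3], distances satisfy $\frac d{dt}d_t\ge-C(\max_M R)^{1/2}$ at late times.

We also use pseudolocality [P, Theorem 10.3], Shi's estimates with initial derivative bounds [MT, Chapter 3], uniqueness of complete Ricci flows of bounded curvature [CZ], and Schauder theory for parabolic systems.

For a round point the Theorem holds with $k=2$ and $\mathcal R=3/2$, so we exclude this case. We may also assume that $M$ contains no $\mathbb{RP}^2$. Indeed, the fundamental group of a closed orientable 3-manifold is a free product of finite and torsion-free groups. So $M$ has a finite orientable cover with torsion-free fundamental group, and this cover contains no $\mathbb{RP}^2$. The conclusions descend to $M$. For (B), this is because $\partial_t\rho=0$ characterizes the Bryant tip among the pointed models in (K1).

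Thus the only models are the cylinder and the Bryant soliton.

**Lemma 1.** *The set $\Sigma$ is compact, and $R$ is locally uniformly bounded on $M\setminus\Sigma$. Moreover $\Sigma=\Sigma_I\sqcup\Sigma_{II}$, where:*

1. *$\Sigma_I$ is compact, $\tau R\to1$ uniformly on it, and all blow-up limits based on it are cylinders.*
2. *$\Sigma_{II}$ is open and is not all of $M$. For $q\in\Sigma_{II}$ we have $\tau R(q,t)\to\infty$, and $(M,R(q,t)g(t),q)$ converges to the Bryant soliton based at its tip. Some fixed neighbourhood of $q$ lies in $B_t(q,2\sqrt{\rho(q,t)})$ for all late $t$.*

*Proof.* By (K1), $|\partial_t\rho|\le C$ wherever $R$ is large. So, for a fixed late $t_0$,
$$\Sigma=\{q:R(q,t)\ge1/(C\tau)\text{ for all }t\ge t_0\},$$
and the first assertion follows.

Suppose $q_i\in\Sigma$, $t_i\to0$ and $\rho(q_i,t_i)\ge c|t_i|$. We claim that every blow-up limit is a cylinder. Otherwise, after rescaling by $|t_i|^{-1}$, we obtain a Bryant soliton with some tip curvature $K$. Since $q_i\in\Sigma$, the rescaled curvature at $q_i$ reaches $2K$ within rescaled time $1$. Apply (K1) at that moment. The new limit extends the old one, so it is the same soliton. But there $R\le K$, a contradiction.

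Hence $y=\rho/\tau$ satisfies $\tau\partial_ty=y-1+o(1)$ uniformly on $\Sigma\cap\{y\ge c\}$, for each $c>0$. Since $y\le C$ on $\Sigma$, we get $y\le1+o(1)$ uniformly. Also, if $y\le1-\epsilon$ at a time that is late depending only on $\epsilon$, then $y\to0$. Define $\Sigma_I$ by $y\to1$ and $\Sigma_{II}$ by $y\to0$. This proves (1).

Let $q\in\Sigma_{II}$. Since $\rho=o(\tau)$, we have $\liminf|\partial_t\rho(q,t)|=0$. Suppose $\partial_t\rho(q,t)\not\to0$. Then there are $c\in(0,1)$ and intervals $[t_i',t_i]$, tending to $0$, on which $|\partial_t\rho|\le c$, with $|\partial_t\rho|(t_i')\to0$ and $|\partial_t\rho|(t_i)=c$. The limit at $(q,t_i)$ is a Bryant soliton based away from its tip. Along the base point $|\partial_t\rho|$ is positive and tends to $1$ backward in time. So the rescaled lengths of the intervals can be neither bounded nor unbounded. This contradiction proves convergence to the tip.

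The limit has $\mathrm{Ric}>0$. So for late $t$ and $t'=t+\rho(q,t)$,
$$B_t\big(q,\sqrt{\rho(q,t)}\big)\subset B_{t'}\big(q,\sqrt{\rho(q,t')}\big).$$
Iteration gives the neighbourhood in (2), and shows that $\Sigma_{II}$ is open. If $\Sigma_{II}=M$, compactness would give $\operatorname{diam}M\le C\sqrt{\rho(q,t)}$. This is impossible because the limit is noncompact. ∎

**Lemma 2.** *For each small $\eta>0$ there is $R_\eta$ such that the following holds whenever $R(q,t)\ge R_\eta$.*

1. *If $E(q,t)=\eta$, then $\partial_tE(q,t)>0$.*
2. *If $E(q,t)\ge\eta$, the component $\mathcal K$ of $\{E(\cdot,t)\ge\eta\}$ containing $q$ is a closed ball, called an $\eta$-cap. We have $\max_{\mathcal K}R\le C_\eta\min_{\mathcal K}R$. On $\partial\mathcal K$ we have $E=\eta$ and*
$$|\nabla\rho|^2\max_{\mathcal K}R=1+o_\eta(1),$$
*where $o_\eta(1)\to0$ as $\eta\to0$.*

*Proof.* By (K2), these statements hold on the Bryant soliton, where $\eta$ is a regular value of $E$. Since $E=0$ on the cylinder, the lemma follows from (K1) by compactness. ∎

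The main work is the following local statement.

**Proposition 3.** *Each $p\in\partial\Sigma_I$ has a compact neighbourhood $N$ with these properties.*

1. *$\Sigma_I\cap N$ lies in the interior of $N$, and in $B_t(p,C\sqrt\tau)$ for late $t$.*
2. *If $N\cap\Sigma_{II}=\emptyset$, then $\tau\max_NR\to1$. Otherwise there are an integer $k\ge3$ and $\mathcal R>0$ such that $\tau^{2-2/k}\max_NR\to\mathcal R$, and $\tau^{2-2/k}R(q,t)\to\mathcal R$ for each $q\in N\cap\Sigma_{II}$.*

*Proof of the Theorem, assuming Proposition 3.* Cover the compact set $\partial\Sigma_I$ by the interiors of finitely many such sets $N_i$, with centres $p_i$.

Let $U$ be a component of $\Sigma_{II}$. Then $\emptyset\ne\partial U\subset\partial\Sigma_I$, so $U$ meets some $N_i$. By Lemma 1, nearby points of $U$ converge to the same tip. By connectedness, any $q,q'\in U$ satisfy $R(q,t)/R(q',t)\to1$ and $d_t(q,q')\to0$. So every $q\in\Sigma_{II}$ has the curvature asymptotics of one of the $N_i$. Lemma 1 also gives a neighbourhood $V$ of $q$ with $\sup_VR=(1+o(1))R(q,t)$.

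Now cover $M$ by the interiors of the $N_i$, the interior of $\Sigma_I$, such sets $V$, and open sets on which $R$ is bounded. A finite subcover gives (A), and with Lemma 1 it gives (B).

For (C), suppose $\Sigma_I\ne M$. The set $\Sigma_I\setminus\bigcup N_i$ is open, and by property (1) it is closed. So it is empty, and $\Sigma_I\subset\bigcup B_t(p_i,C\sqrt\tau)$. For $q,q'$ in one component $U$, integrating (K4) and using (A) gives $d_t(q,q')\le C\tau^{1/k}$, with $C$ independent of $U$. This extends to $\overline U$, which meets $\Sigma_I$. ∎

## 3. Necks in DeTurck gauge

Let $\sigma$ be the round metric of scalar curvature $1$ on $S^2=\{\theta\in\mathbb R^3:|\theta|=1\}$. Let $\bar g(t)=dx^2+\tau\sigma$. Its connection $\bar\nabla$ is independent of $t$.

Using $\bar g(t)$-orthonormal frames, we regard $h=g-\bar g$ as a function of $(x,t)$ with values in the space $X$ of complex $C^{20}$ sections of $\mathrm{Sym}^2(\mathbb R\oplus T^*S^2)$. For example, $h=u\sigma$ represents $dx^2+\tau(1+u)\sigma$.

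The Ricci–DeTurck equation relative to $\bar\nabla$ is
$$\partial_th=\partial_x^2h+\tau^{-1}Ah+Q(t,h,\bar\nabla h,\bar\nabla^2h).\tag{1}$$
Here $Q$ is quasilinear, is rational in $h$ and its derivatives, and vanishes to second order. Thus (1) makes sense for small complex $h$.

The operator $A$ is read off from the Lichnerowicz Laplacian. It equals $\Delta_\sigma$ on the $dx^2$ component and on the mixed components. It equals $\Delta_\sigma+1$ on the spherical trace and $\Delta_\sigma-1$ on the spherical trace-free part. The eigenvalues of $\Delta_\sigma$ are $-l(l+1)/2$ on functions, and are at most $-1/2$ on 1-forms. So $A$ has:

- the eigenvalue $1$, with eigenvector $\sigma$;
- the eigenvalue $0$, with eigenvectors $dx^2,\theta_1\sigma,\theta_2\sigma,\theta_3\sigma$;
- spectrum in $(-\infty,-\frac12]$ on the $L^2$-orthogonal complement $X_-$ of these vectors.

In particular, for an absolute constant $C_0$ and all $\lambda\in(0,\frac12]$,
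$$\|\lambda^{-A}v\|_X\le C_0\sqrt\lambda\,\|v\|_{C^0}\qquad(v\in X_-).\tag{2}$$
We enlarge $C_0$ once, in Lemma 6. Fix $\lambda\le1/400$ with $\vartheta:=C_0\sqrt\lambda\le1/4$. Other constants may depend on $\lambda$.

Put
$$|h|(x)=\max_{i+l\le20}\ \sup_{S^2}\big|(\sqrt\tau\,\partial_x)^i\nabla_\sigma^lh\big|(x),\qquad\|h\|=\sup_x|h|(x).$$
The next two lemmas concern the time interval $[-1,-\lambda]$, and are applied after parabolic rescaling. Their estimates at time $-\lambda$ also hold at every intermediate time, with four derivatives in place of twenty on the left. A *small solution* is one that is small in the parabolic Hölder space $C^{4,1/2}$.

The solution operator of the linear part of (1) is $\mathcal L=\lambda^{-A}e^{(1-\lambda)\partial_x^2}$.

**Lemma 4.** *There is $\epsilon_1>0$ such that (1) has a unique small solution on $\mathbb R\times S^2\times[-1,-\lambda]$ for each complex initial value $f$ with $\|f\|\le\epsilon_1$. Its final value $\Phi f$ depends holomorphically on $f$. With $[f]_x=\sup_ye^{-|x-y|}|f|(y)$, we have $|\mathcal Lf|(x)\le C[f]_x$ and*
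$$|\Phi f-\Phi f'-\mathcal L(f-f')|(x)\le C(\|f\|+\|f'\|)\,[f-f']_x.\tag{3}$$

*Proof.* Schauder estimates and the contraction principle give a solution of norm at most $C\|f\|$, holomorphic in $f$. The difference of two solutions solves a linear system whose coefficients differ from those of the linear part of (1) by $O(\|f\|+\|f'\|)$. Conjugating by $\cosh(\cdot-x)$ only adds bounded lower-order terms. So Schauder estimates hold with this weight, and they give (3). Interior estimates supply the higher derivatives at the final time. ∎

Define the plane domain
$$D(\ell)=\bigcup_{-\ell<x<\ell}B\big(x,\tfrac12(\ell-|x|)\big)\subset\mathbb C .$$
It is the interior of the convex hull of $B(0,\ell/2)\cup\{\pm\ell\}$. Thus $B(0,\ell/2)\subset D(\ell)\subset B(0,\ell)$ and $D(\ell-2d)+B(0,d)\subset D(\ell)$.

A *chart* is a smooth embedding $\psi:I\times S^2\to M$, where $I$ is an interval.

**Lemma 5.** *There are $\epsilon_0,L_0>0$ with the following properties. Consider a closed Ricci flow on $[-1,-\lambda]$, and a chart $\psi$ on $(-\ell,\ell)$ for which $h(\cdot,-1)=\psi^*g(-1)-\bar g(-1)$ satisfies $|h|\le\epsilon_0$.*

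**(a)** *On $|x|\le\ell-L_0$, the chart extends to a family $\psi_t$ such that $h=\psi_t^*g-\bar g$ is a small solution of (1). The $x$-coordinate of a fixed point of $M$ has speed at most $C|\bar\nabla h|\le1$.*

**(b)** *Suppose $\|f\|\le\epsilon_1$, and $f=h(\cdot,-1)$ on an interval $[x-L,x+L]$ in the domain of this solution, with $L\ge2$. Then $|h(\cdot,-\lambda)-\Phi f|(x)\le Ce^{-L}$.*

**(c)** *If $h(\cdot,-1)$ extends holomorphically to $D(\ell)$ with $|h|\le\epsilon_0$, then each $h(\cdot,t)$ extends holomorphically to $D(\ell-L_0)$. Statement (b) holds on horizontal segments in this domain.*

**(d)** *Given $\ell_1,\epsilon>0$, if $\ell$ is large enough and $|h(\cdot,-1)|$ is small enough on $(-\ell,\ell)$, then $h(\cdot,-\lambda)$ extends holomorphically to $D(\ell_1)$ with $|h|\le\epsilon$.*

*If the flow is given only on a shorter time interval, then (a) and the intermediate-time version of (b) hold on that interval.*

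*Proof.* (a) First, $\psi^*g(t)-\bar g(t)$ is as small as we wish in $C^{12}$ on $|x|\le\ell-L_0/4$, if $\epsilon_0$ and $1/L_0$ are small. To see this, take a recentred sequence of counterexamples. Pseudolocality and Shi's estimates give a subsequence converging in the fixed charts, on a time interval of definite length. The limit is a complete flow of bounded curvature starting at $\bar g(-1)$, so it equals $\bar g$. Finitely many repetitions cover $[-1,-\lambda]$.

Cut off $\psi^*g-\bar g$ to obtain metrics close to $\bar g(t)$ on the whole cylinder. Solve the harmonic map heat flow from these metrics to $\bar g$, starting at the identity. The contraction principle gives a solution close to the identity in $C^{6,1/2}$, hence a family of diffeomorphisms. Compose $\psi$ with their inverses. By DeTurck's trick we obtain a solution of (1) on $|x|\le\ell':=\ell-L_0/2$, as small as we wish. Fixed points of $M$ move with the DeTurck vector field, up to sign, which gives the speed bound.

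(b) The difference of the two solutions solves a linear parabolic system and vanishes initially on the interval. Multiply it by a cutoff equal to $1$ on $[x-L+1,x+L-1]$, and apply the weighted estimate from Lemma 4.

(c) Let $\hat h$ be a cutoff of $h$ that equals $h$ on $|x|\le\ell'-1$. It solves (1) on the whole cylinder with a small forcing term $F$, supported in $|x|\ge\ell'-1$. Choose a smooth function $\chi$ with
$$(\ell'-5-|x|)_+\le\chi(x)\le(\ell'-2-|x|)_+,\qquad|\chi'|\le1,$$
and with uniformly bounded higher derivatives.

For complex $|\zeta|<1/2$, consider the forced equation with $\partial_x$ replaced by $(1+\zeta\chi')^{-1}\partial_x$, and with initial value $\hat h(x+\zeta\chi(x),-1)$. Since $|\arg(1+\zeta\chi')^{-2}|\le\pi/3$, this system is uniformly parabolic. So it has a unique small solution $H_\zeta$, holomorphic in $\zeta$, with bounds independent of $\ell$.

For real $\zeta$, uniqueness gives $H_\zeta(x,t)=\hat h(x+\zeta\chi(x),t)$, because $\chi=0$ near the support of $F$. Therefore $\zeta\mapsto H_\zeta(x,t)$ continues $h(\cdot,t)$ to the disc $B(x,\chi(x)/2)$. These continuations agree on overlaps, since they agree on the real axis. The discs cover $D(\ell'-5)$.

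By the identity theorem and Cauchy's estimates, the continuation is a small solution of (1) on each horizontal segment of $D(\ell'-7)$. So the proof of (b) applies.

(d) Restrict to $\ell'=\ell_1+10$. Repeat the proof of (c) with $\chi(x)(t+1)/(1-\lambda)$ in place of $\chi(x)$. The initial value now needs no continuation. The equation acquires a first-order term whose coefficient is bounded in terms of $\ell_1$. This only affects the required smallness. ∎

## 4. The three leading modes

A *state* at $(q,t)$ consists of numbers $r,\nu>0$ and $\alpha,\beta\in\mathbb R$, together with a chart $\psi$. Put
$$\delta=|\alpha|+|\beta|+\nu,\qquad L=(\log\delta)^2,\qquad\omega=\nu+\delta^{3/2},\qquad\Theta=t+r.$$
We require that $\delta<1/100$, that $\psi$ is defined on $[-L,L]$, that $q$ has coordinate $x=0$, and that
$$r^{-1}\psi^*g(t)=dx^2+\big(1+\alpha x+\beta(x^2-2)\big)\sigma+f,\qquad|f|(x)\le\nu(1+|x|)^3 .$$
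The norm is taken with $\tau=1$. The number $\Theta$ is the singular time predicted by the state.

**Lemma 6.** *There is $\delta_*>0$ such that the following holds for each state with $\delta\le\delta_*$. Put $t'=t+(1-\lambda)r$. For $s\in[t,t']$ with $s<0$,*
$$\begin{gathered}\rho(q,s)=(1+O(\delta))(\Theta-s),\qquad|\nabla\rho|(q,s)=\sqrt r\,\big(|\alpha|+O(\omega)\big),\\ \phi(q,s)=-2\beta+O(\omega).\end{gathered}\tag{4}$$
*If $t'<0$, there is a state at $(q,t')$ with*
$$\begin{aligned}r'&=\lambda r(1+O(\omega)),&\qquad\alpha'&=\lambda^{-1/2}\alpha+O(\omega),\\ \beta'&=\beta+O(\omega),&\nu'&=\vartheta\nu+\delta^{3/2}.\end{aligned}\tag{5}$$
*Its chart lies in the part $|x|\le L/2$ of the old chart, evolved by Lemma 5.*

*Proof.* Rescale and translate time so that $r=1$ and $t=-1$. Initially $|h|\le C\delta L^3$. Cut off the initial value near $\pm L$, and apply Lemmas 4 and 5. On $|x|\le L/2$, the solution equals
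$$\tau^{-1}\big(\alpha x+\beta(x^2-2\tau)\big)\sigma,$$
plus the linear evolution of the cutoff of $f$, plus $O(\delta^2L^6)$. The coordinate of $q$ moves by $O(\delta)$.

For the metric $dx^2+S(x)\sigma$ we have
$$R=\frac1S-\frac{2S''}S+\frac{S'^2}{2S^2},\qquad\mathrm{Ric}(\partial_x,\partial_x)=-\frac{S''}S+\frac{S'^2}{2S^2}.\tag{6}$$
This gives (4).

At the final time put $x=\sqrt\lambda\,y$. The explicit term becomes $(\lambda^{-1/2}\alpha y+\beta(y^2-2))\sigma$. Let $f_1$ be the result of applying $e^{(1-\lambda)\partial_x^2}$ to the cutoff of $f$. It and its $x$-derivatives are bounded by $C\nu(1+|x|)^3$, with $C$ independent of $\lambda$. We split $\lambda^{-A}f_1$ into three parts.

- From the $\sigma$-component, subtract its Taylor polynomial of degree two at $0$. The remainder is at most $C\lambda^{-1}\lambda^{3/2}\nu(1+|y|)^3$.
- From the $\ker A$-component, subtract its value at $0$. The remainder is at most $C\sqrt\lambda\,\nu(1+|y|)^3$.
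- By (2), the $X_-$-component is at most $C\sqrt\lambda\,\nu(1+|y|)^3$.

These bounds include the derivatives in our norm, and their constants are absolute. We take $C_0$ larger than the sum of these constants.

The subtracted terms have coefficients $O(\nu)$. Absorb them by changing $r,\alpha,\beta$, by rescaling $y$, and by a Möbius transformation of $S^2$. The last of these removes the terms $\theta_i\sigma$ to first order. Then translate $y$ by $O(\delta)$ to recentre at $q$. On $|y|\le3L$, all remaining errors are $O(\delta^2L^6)$, hence at most $\delta^{3/2}$.

This gives (5). Finally, (5) implies $\delta'\ge c\delta$. So $L'\le2L$, and the new chart is long enough. ∎

We can iterate Lemma 6 until $\delta>\delta_*$ or $t'\ge0$. Index the resulting states by $i=0,1,\dots$.

**Lemma 7.** *Along this iteration the following hold.*

**(a)** *$r_i\omega_i\le Cr_0\omega_0$ and $|\Theta_i-\Theta_0|\le Cr_0\omega_0$.*

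**(b)** *Suppose $\Theta_0>0$ and $\kappa=r_0\omega_0/\Theta_0$ is small. Then $q\notin\Sigma$, and for all $s\in[t_0,0)$,*
$$\rho(q,s)=(1+O(\kappa^{2/3}))(\Theta_0-s),\qquad E(q,s)=O(\kappa^{2/3}).$$

**(c)** *Suppose $|\beta_0|+\nu_0\le\kappa|\alpha_0|$ with $\kappa$ small. As long as $|\alpha_i|$ is below a fixed small constant, it grows at each step by a factor between $2$ and $C$, and*
$$\frac{|\beta_i|+\omega_i}{|\alpha_i|}+\Big|\frac{\sqrt{r_i}\,\alpha_i}{\sqrt{r_0}\,\alpha_0}-1\Big|\le C\big(\kappa+|\alpha_i|^{1/2}\big).$$

*Proof.* Fix a large $K$, and decrease $\delta_*$ if necessary. By (5), the quantity $|\alpha|+|\beta|+K\nu$ grows by at most the factor $\lambda^{-0.6}$ per step, while $r'\le\lambda^{0.95}r$. Hence $\omega_i\le C\lambda^{-0.9i}\omega_0$, and $\sum r_i\omega_i\le Cr_0\omega_0$. Since $\Theta'-\Theta=O(r\omega)$, this proves (a).

In (b), we have $r_i>\Theta_i\ge\Theta_0/2$, so $\delta_i^{3/2}\le\omega_i\le C\kappa$. The iteration therefore cannot stop because of $\delta$. It cannot continue forever, since $r_i$ is bounded below. So it ends with $t'\ge0$, and (4) gives the claims.

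In (c), put $Y=(|\beta|+K\nu)/|\alpha|$. While $Y$ and $\alpha$ are small, (5) gives
$$2|\alpha|\le|\alpha'|\le C|\alpha|,\qquad Y'\le\tfrac12Y+C|\alpha|^{1/2},$$
$$\sqrt{r'}\alpha'=\sqrt r\,\alpha\,\big(1+O(Y+|\alpha|^{1/2})\big).$$
Thus $\sum_{n\le i}(Y_n+|\alpha_n|^{1/2})\le C(\kappa+|\alpha_i|^{1/2})$, which proves (c). ∎

**Proposition 8.** *Let $p\in\Sigma_I$. Either $p$ has a neighbourhood as in Proposition 3, or there is $\gamma_0>0$ such that*
$$\tau R\to1\quad\text{uniformly on }B_t(p,\tau^{1/2-\gamma_0}).\tag{7}$$

*Proof.* By Lemma 1, at late times there are states at $p$ with $\delta$ arbitrarily small, and $E(p,t)\to0$. Start the iteration at such a state. By (4),
$$\delta_j\le C\big(E(p,t_j)+\nu_j\big).$$
With the recursion for $\nu_j$, this keeps $\delta_j$ small. Since $p\in\Sigma$, (4) also rules out $t'\ge0$. So the iteration continues forever, with $\delta_j\to0$ and $t_j\to0$. Lemma 7(a) gives $|\Theta_j|\le Cr_j\omega_j$. Hence $\tau_j:=|t_j|=r_j(1+O(\omega_j))=\lambda^{j+o(j)}$.

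Put $m_j=|\alpha_j|+|\beta_j|$, and fix a large $K$.

*Case 1: $\nu_j>m_j/K$ for all large $j$.* Then $\nu_{j+1}\le\nu_j/2$ eventually, so $\delta_j\le C2^{-j}$. In unrescaled axial length, the $j$-th chart gives $|h|\le\delta_j^{1/2}$ on $|x|\le L_j\sqrt{\tau_j}/2$.

Apply Lemmas 4 and 5 repeatedly. At each step discard $L_j/8$ times the current length scale from each end. After $n$ steps we have $|h|\le C^n\delta_j^{1/2}$ on $|x|\le L_j\sqrt{\tau_j}/4$, provided $C^n\le2^{j/4}$. Throughout, $|x(p)|\le2\sqrt{\tau_j}$.

So for some $a>0$ we have $\tau R=1+o(1)$ on $B_t(p,\sqrt{\tau_j})$ whenever $\tau_j^{1+2a}\le\tau\le\tau_j$. Given a small $\tau$, choose $j$ with $\tau_j^{1+2a}\le\tau\le\tau_j^{1+a}$. This proves (7).

*Case 2: $\nu_j\le m_j/K$ for arbitrarily large $j$.* By (5), this inequality is eventually preserved, and then $m_{j+1}\ge0.9\,m_j$. The recursion for $\nu_j$ now shows that $\nu_j/m_j^{3/2}$ is bounded. So $\omega_j=O(m_j^{3/2})$.

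Fix $\epsilon>0$. If $|\alpha_j|\ge\epsilon|\beta_j|$ for a sufficiently large $j$, this inequality persists and $|\alpha_j|$ at least doubles at each step. That is impossible. Hence $\alpha_j=o(\beta_j)$, and $\beta_j$ eventually has a constant sign.

Suppose $\beta_j<0$. By (6), the minimum $\phi_j$ of $\phi(\cdot,t_j)$ on the $j$-th chart is $(2+o(1))|\beta_j|$. Rescale this step to $[-1,-\lambda]$. By (K3), in the evolving chart $v=\phi-\phi_j$ satisfies
$$\partial_tv\ge\Delta v+\langle W,\nabla v\rangle+2c\phi_jv+c\phi_j^2,\qquad|W|\le C .$$
Initially $v\ge0$, and $v\ge-C$ at $|x|=L_j-L_0$. The maximum principle gives
$$v\ge c\phi_j^2(t+1)-Ce^{C(t+1)-L_j}\cosh x .$$
Since $e^{-L_j/2}=o(\phi_j^2)$, we get $\phi_{j+1}\ge\phi_j>0$ for large $j$. This contradicts $\phi_j\to0$.

Thus $\beta_j>0$. Let $q$ have coordinate $\xi$ in the $j$-th chart, with $2\le|\xi|\le4/\sqrt\lambda$. Recentring and rescaling the chart gives a state at $(q,t_j)$ with
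$$r^*=r_j\big(1+\beta_j\xi^2+o(\beta_j)\big),\quad\alpha^*=(2\xi+o(1))\beta_j,\quad\beta^*=(1+o(1))\beta_j,\quad\nu^*=o(\beta_j).$$
The chart is long enough, because $\delta^*\ge2\delta_j$ implies $L^*\le L_j-\sqrt{L_j}$. We have $\Theta^*\ge3\beta_jr_j$. So Lemma 7(b) applies with $\kappa=o(1)$ as $j\to\infty$.

Let $N$ be the set $|x|\le2$ in the $j_0$-th chart, with $j_0$ large. If a point has $|x|<2$ in all charts with $j\ge j_0$, then it lies in $\Sigma_I$ and in $B_t(p,C\sqrt\tau)$. Every other point of $N$ has a first index $j\geq j_0$ with $2\le|x|\le4/\sqrt\lambda$. Before that time, $\tau R=1+o(1)$. Afterwards, $\rho=(1+o_{j}(1))(\Theta^*+\tau)$, where $o_j(1)\to0$ as $j\to\infty$.

Points leaving at any of finitely many given indices thus have uniformly bounded curvature. It follows that $\tau\max_NR\to1$, and $N$ has the required properties. ∎

## 5. Degenerate necks have finite order

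**Proposition 9.** *Suppose $p\in\partial\Sigma_I$ satisfies (7). Then there are an integer $k\ge3$, real constants $c_*\ne0$ and $c_1>0$, and, for late $t$, a continuous family of charts $\psi_t$ on $|x|\le2c_1\tau^{1/k}$, with the following properties uniformly as $t\to0$.*

1. *$\partial_x^i(\rho-\tau-c_*x^k)=o(\tau^{1-i/k})$ for $i=0,1,2$. Also $\rho\asymp\tau$ and $E=o(1)$.*
2. *The curves $x\mapsto\psi_t(x,\theta)$ have speed $1+o(1)$ and acceleration $o(\tau^{-1/2})$. They make an angle $o(1)$ with the least Ricci eigendirection.*
3. *The $x$-coordinate of a fixed point of $M$ has speed $O(\tau^{-1/2})$, and $x(p)=O(\sqrt\tau)$.*

The proof has five steps.

### Step 1. An almost conserved holomorphic function

For small $(u,a,b)\in\mathbb C\times\mathbb C\times\mathbb C^3$, put
$$G(u,a,b)=a\,dx^2+\Big((1+u)\frac{1-b\cdot b}{(1-b\cdot\theta)^2}-1\Big)\sigma\in X .$$
For real parameters this represents a round cylinder, pulled back by a dilation of $x$ and a Möbius map. Conformal maps of $S^2$ are harmonic, so its DeTurck vector field vanishes. Hence $G(u/\tau,a,b)$ solves (1) and has scalar curvature $1/(\tau+u)$. By analyticity, both statements hold for complex parameters.

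The differential of $G$ at $0$ is an isomorphism onto $\mathbb C\sigma\oplus\ker A$. So each small $h\in X$ has a unique decomposition
$$h=G(u,a,b)+v,\qquad v\in X_-,$$
with $u,a,b,v$ small and holomorphic in $h$.

Fix $\gamma\in(0,\gamma_0]$ with $\lambda^\gamma\ge1/2$. Then choose $\varepsilon$ small, and then $\Lambda$ large. In this section put
$$\tau_j=\lambda^j,\qquad t_j=-\tau_j,\qquad\Lambda_j=\Lambda\tau_j^{-\gamma},\qquad d_j=\Lambda_j\sqrt{\tau_j}.$$
Note that $d_{j+1}\le d_j/10$. Call a holomorphic $X$-valued function *$j$-admissible* if
$$|u|\le\varepsilon,\qquad|a|+|b|\le\varepsilon(2-\tau_j^\gamma),\qquad\|v\|_X\le\Lambda_j^{-1}.$$

Fix a cutoff $\chi$ that is supported in $[-1,1]$ and equals $1$ on $[-\frac12,\frac12]$. If $h$ is $j$-admissible on $B(z,2d_j)$, define
$$(\mathcal F_jh)(z)=(\Phi f_z)(0),\qquad f_z(x)=\chi(x/\Lambda_j)\,h(z+\sqrt{\tau_j}\,x).$$
This is a localized version of the evolution from $t_j$ to $t_{j+1}$. It is holomorphic in $z$, whatever the shape of the domain of $h$. By (3) and Cauchy's estimates, two $j$-admissible functions satisfy
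$$\|(\mathcal F_jh-\mathcal F_j\tilde h)(z)\|_X\le C\sup_{B(z,2d_j)}\|h-\tilde h\|_X.\tag{8}$$

Cauchy's estimates also give $|f_z-h(z)|(x)\le C\varepsilon\Lambda_j^{-1}(1+|x|)$. Apply (3) to $f_z$ and the constant function $h(z)$, and then to $h(z)$ and $G(u,a,b)$. With the parameters evaluated at $z$, we get
$$(\mathcal F_jh)(z)=G(u/\lambda,a,b)+\lambda^{-A}v+O(\varepsilon\Lambda_j^{-1}).$$

Now let $h'=\mathcal F_jh+O(e^{-\Lambda_j/2})$. Its parameters satisfy
$$(u',a',b')=(u/\lambda,a,b)+O(\varepsilon\Lambda_j^{-1}),\qquad\|v'\|_X\le(\tfrac14+C\varepsilon)\Lambda_j^{-1}\le\Lambda_{j+1}^{-1}.$$
Since $\Lambda$ is large, we conclude that
$$|\tau_{j+1}u'-\tau_ju|\le\tfrac\varepsilon4\,\tau_{j+1}^{1+\gamma},\qquad h'\text{ is $(j+1)$-admissible wherever }|u'|\le\varepsilon.\tag{9}$$

### Step 2. Holomorphic charts for the flow

Rescale the flow so that a sufficiently late time becomes $t_0=-1$. By (7), we may assume
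$$|\tau_jR-1|\le\Lambda^{-1}\quad\text{on }B_{t_j}(p,200d_j),\quad\text{for all }j\ge0.\tag{10}$$

We construct charts at the times $t_j$. Write $x_j$ for the coordinate of $p$ and $h_j$ for the metric perturbation. We require that $h_j$ extends to a $j$-admissible function on
$$D_j=x_j+D(\ell_j),\qquad\text{where }\ell_j\ge100d_j .$$
For $j=0$, such a chart comes from Lemma 1 and Lemma 5(d), applied on the preceding time step.

Given the $j$-th chart, Cauchy's estimates give $|h_j|\le C\varepsilon$ on $x_j+D(\ell_j-2d_j)$. Apply Lemma 5 there. We obtain $|x_{j+1}-x_j|\le\sqrt{\tau_j}$ and a holomorphic function $h_{j+1}$ on $x_j+D(\ell_j-3d_j)$. For $z\in x_{j+1}+D(\ell_j-10d_j)$ we have $B(z,2d_j)\subset x_j+D(\ell_j-4d_j)$, and
$$h_{j+1}(z)=(\mathcal F_jh_j)(z)+O(e^{-\Lambda_j/2}).\tag{11}$$
Let $\ell_{j+1}$ be the largest $\ell\le\ell_j-10d_j$ such that $|u_{j+1}|\le\varepsilon$ on $x_{j+1}+D(\ell)$. Admissibility follows from (9).

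We must check that $\ell_{j+1}$ exists and is at least $100d_{j+1}$. For real $x$ with $|x-x_j|\le40d_j$, admissibility and Cauchy's estimates give $\tau_jR=(1+u_j)^{-1}+O(\Lambda_j^{-1})$. By (10), $|u_j|\le C/\Lambda$ on this interval. Also $|u_j|\le\varepsilon$ on the disc $B(x_j,40d_j)$. For large $\Lambda$, the two-constants theorem gives $|u_j|\le\lambda\varepsilon/2$ on $B(x_j,25d_j)$. Then (9) gives $\ell_{j+1}\ge24d_j\ge100d_{j+1}$. This completes the construction.

Translate $x$ so that $\lim x_j=0$. Then $|x_j|\le2\sqrt{\tau_j}$ and
$$B(0,\ell_j/3)\subset D_j\subset B(0,2\ell_j).$$
Put $w_j=\tau_ju_j$, which is real on the real axis. By (9),
$$|w_j-w_{j-1}|\le\tfrac\varepsilon4\tau_j^{1+\gamma}\quad\text{on }D_j.\tag{12}$$

Call $j\ge1$ *active* if $\ell_j<\ell_{j-1}-10d_{j-1}$. In that case $\sup_{D_j}|w_j|=\varepsilon\tau_j$. If $i$ is the last active index not exceeding $j$, or $i=0$ when there is none, then
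$$\ell_j\ge\ell_i-12d_i\ge\ell_i/2.\tag{13}$$

Finally, $\ell_j\to0$. Otherwise, since coordinates move by at most $2\sqrt{\tau_j}$ after time $t_j$, a fixed neighbourhood of $p$ would remain in the central part of all later charts. There $\frac12\le\tau R\le2$. This neighbourhood would lie in $\Sigma_I$, contrary to $p\in\partial\Sigma_I$.

### Step 3. Either the order is finite, or $\ell_j$ decays slowly

We claim that one of the following holds:
$$\ell_j\asymp\tau_j^{1/k}\ \text{ and }\ \sup_{D_j}|w_j-c_*z^k|=o(\tau_j),\quad\text{for an integer }k\ge3\text{ and a real }c_*\ne0;\tag{14}$$
$$\ell_j\ge c\,j^{-K}\ \text{ for all }j\ge1,\quad\text{for some }c,K>0.\tag{15}$$

For real $m\ge2$ put $Z(m)=\sup_j\tau_j^{1/m}/\ell_j$. Then $Z(2)<\infty$. Suppose $Z(m)<\infty$, and put $n=(1+\gamma/2)m$.

Let $f_0=w_0$ and $f_i=w_i-w_{i-1}$. Let $P_i$ be the sum of the Taylor terms of $f_i$ at $0$ of degree less than $n$. Put $y=12\ell_j/\ell_i$. By (12), the Taylor term of degree $s$ is at most $\tau_i^{1+\gamma}(y/2)^s$ on $D_j$. So the following bounds hold on $D_j$.

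- If $y\le1$, then $i<j$ and $|f_i-P_i|\le2\tau_i^{1+\gamma}y^n$.
- If $y>1$, then $|P_i|\le2\tau_i^{1+\gamma}y^n$. If also $i\le j$, then $|f_i|\le\tau_i^{1+\gamma}y^n$.

Moreover $\tau_i^{1+\gamma}y^n\le\tau_i^{\gamma/2}(12Z(m)\ell_j)^n$. Hence $P=\sum_iP_i$ converges to a real polynomial of degree less than $n$, and
$$\sup_{D_j}|w_j-P|\le C\big(12Z(m)\ell_j\big)^n,\tag{16}$$
with $C$ independent of $m$ and $j$.

Suppose $P\ne0$, with lowest term $c_*z^k$. Then $w_j=c_*z^k+o(\ell_j^k)$ on $D_j$. The bound $|w_j|\le\varepsilon\tau_j$ gives $\ell_j^k\le C\tau_j$. The reverse inequality holds at active indices, and then at all indices by (13). Since $\ell_j\ge\tau_j^{1/2-\gamma}$, we have $k\ge3$. This is (14).

Suppose $P=0$. At active indices, (16) gives $\tau_j^{1/n}/\ell_j\le CZ(m)$. By (13), $Z(n)\le C'Z(m)$, with $C'$ independent of $m$. We then repeat the argument with $n$ in place of $m$.

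If $P=0$ at every stage, then $Z(m)\le Cm^K$ for all $m=2(1+\gamma/2)^i$. Choosing such an $m$ in $[j,2j]$ gives $\ell_j\ge\lambda/Z(m)$. This is (15).

### Step 4. Slow decay is impossible

Assume (15). Since $\ell_j\to0$, there are arbitrarily large $J$ with
$$\ell_J-\ell_{J+1}\ge J^{-K-2}.$$
Otherwise summation would give $\ell_j=O(j^{-K-1})$. Fix such a large $J$. As $d_J$ is exponentially small in $J$, the index $J+1$ is active.

The three circles theorem does not apply to the nested domains $D_j$. We therefore evolve $h_J$ by the operators $\mathcal F_j$ on domains to which it does apply, and compare the result with the true flow.

*Conformal discs.* Let $\varphi:D_J\to B(0,1)$ be a Riemann map with $\varphi(x_J)=0$. Put $\Omega(s)=\{|\varphi|<e^{-s}\}$. We need three estimates.

- By the Schwarz lemma, $\Omega(s)\subset B(x_J,\ell_Je^{-s})$.
- The inverse $F$ of $\varphi$ is a convex univalent map, so $|F'|\ge|F'(0)|/4\ge\ell_J/8$. Thus $|\varphi'|\le8/\ell_J$.
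- For $0<y<1$ we have $1-|\varphi|\ge y^4$ on $x_J+D((1-y)\ell_J)$. Indeed, the hyperbolic density of $D_J$ is at most $2/\operatorname{dist}(\cdot,\partial D_J)$. Integrating along rays bounds the hyperbolic distance from $x_J$ by $4\log(1/y)$.

Put $s_*=J^{-4K-8}$. For large $J$, the third estimate gives $D_{J+1}\subset\Omega(s_*)$. The second estimate and (15) give
$$\Omega(s+s_*/4)+B(0,2d_J)\subset\Omega(s)\qquad(0\le s\le\sqrt J).\tag{17}$$

*The comparison sequence.* Set $\tilde h_J=h_J$ and $s_J=0$. Suppose $\tilde h_j$ is $j$-admissible on $\Omega(s_j)$, with $s_j\le\sqrt J$. By (17) we can define
$$\tilde h_{j+1}=\mathcal F_j\tilde h_j\quad\text{on }\Omega(s_j+s_*/4).$$
Let $s_{j+1}$ be the least $s\ge s_j+s_*/4$ such that $|\tilde u_{j+1}|\le\varepsilon$ on $\Omega(s)$, or $\infty$ if there is none. In the first step, require $s\ge s_*$ instead. Stop at the first index $n$ with $s_n>\sqrt J$.

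Put $\Delta_j=s_j-s_{j-1}$. We claim that, whenever $s_j$ is defined and finite,
$$\sup_{\Omega(s_j)}|\tilde u_j|\ge\varepsilon(1-\tau_J^\gamma),\qquad\Delta_j\ge(1-C_1\tau_J^\gamma)^{j-J-1}s_*\ge s_*/2,\tag{18}$$
with $C_1$ independent of $J$.

For $j=J+1$, the second inequality is clear. If $s_{J+1}>s_*$, the supremum equals $\varepsilon$. If $s_{J+1}=s_*$, the first inequality follows from (9), because $D_{J+1}\subset\Omega(s_*)$ and $J+1$ is active.

Suppose (18) holds up to $j$, and $s_j\le\sqrt J$. By Hadamard's three circles theorem,
$$H(s)=\log\sup_{\Omega(s)}\big(|\tilde u_{j-1}|/\varepsilon\big)$$
is convex for $s\ge s_{j-1}$. We have $H(s_{j-1})\le0$. By (9) and (18), $H(s_j)\ge\log\lambda-C\tau_J^\gamma$. Put $y=1-C_1\tau_J^\gamma$. Convexity gives
$$H(s_j+y\Delta_j)\ge(1+y)(\log\lambda-C\tau_J^\gamma)\ge2\log\lambda+(C_1|\log\lambda|-2C)\tau_J^\gamma .$$
Two applications of (9) give $|\lambda^2\tilde u_{j+1}-\tilde u_{j-1}|\le\varepsilon\tau_J^\gamma$. So, if $C_1$ is a large enough fixed constant,
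$$\sup_{\Omega(s_j+y\Delta_j)}|\tilde u_{j+1}|>\varepsilon .$$
Since $y\Delta_j>s_*/4$, it follows that $\Delta_{j+1}\ge y\Delta_j$. It also follows that $\sup_{\Omega(s_{j+1})}|\tilde u_{j+1}|=\varepsilon$ if $s_{j+1}$ is finite.

Finally, $j-J\le2\sqrt J/s_*$ is polynomial in $J$, while $\tau_J^\gamma$ is exponentially small. So $y^{j-J}\ge1/2$. This proves (18).

Thus the process stops, with $n-J\le1+2\sqrt J/s_*$. Whether or not $s_n$ is finite, there is a point $z$ in the domain of $\tilde h_n$ with
$$z\in\Omega(\sqrt J),\qquad|\tilde u_n(z)|>\varepsilon/2.\tag{19}$$

*Comparison with the flow.* We have $|z|\le2\sqrt{\tau_J}+\ell_Je^{-\sqrt J}$. By (15), $\ell_{n+1}$ is bounded below by a negative power of $J$. So $z\in D_{n+1}$, and (12) gives
$$|u_n(z)|\le2\lambda\varepsilon.\tag{20}$$

Let $\mathcal E_j$ be the supremum of $\|h_j-\tilde h_j\|_X$ over the intersection of $D_j$ with the domain of $\tilde h_j$. For a point in this intersection at index $j+1$, the disc of radius $2d_j$ about it lies in $D_j\cap\Omega(s_j)$. So (8) and (11) give
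$$\mathcal E_J=0,\qquad\mathcal E_{j+1}\le C\mathcal E_j+Ce^{-\Lambda_J/2}.$$
Hence $\mathcal E_n\le(2C)^{n-J}e^{-\Lambda_J/2}$. Now $n-J$ is polynomial in $J$, whereas $\Lambda_J$ is exponential in $J$. So $\mathcal E_n\to0$ as $J\to\infty$. This contradicts (19) and (20).

Therefore (14) holds.

### Step 5. Conclusion

Use the charts supplied by Lemma 5 between the times $t_j$. For $t\in[t_j,t_{j+1}]$ and $z\in D_{j+1}$, apply the intermediate-time versions of the estimates in Step 1. They show that the scaled 4-jet of $h$ at $(z,t)$ differs by $O(\Lambda_j^{-1})$ from that of the axially constant tensor
$$G\big(w_j(z)/\tau,\ a_j(z),\ b_j(z)\big).$$
In particular, $E=o(1)$ at real points.

Scalar curvature is a rational function of the 2-jet of the metric. So $\rho$ extends holomorphically in $z$, and by (14),
$$\rho=\tau+w_j(z)+O(\tau\Lambda_j^{-1})=\tau+c_*z^k+o(\tau)\quad\text{on }D_{j+1}.$$
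This domain contains a disc about $0$ of radius comparable to $\tau^{1/k}$. Cauchy's estimates give property (1), if $c_1$ is small.

For $i\le j$ we have $|a_j-a_i|\le C\tau_i^\gamma$ on $D_j$, and the domains $D_j$ shrink to $0$. So $\sup_{D_j}|a_j-a_\infty|\to0$ for a real constant $a_\infty$. Replace $x$ by $\sqrt{1+a_\infty}\,x$, and adjust $c_*$ and $c_1$. This gives property (2). Property (3) follows from Lemma 5(a) and $|x_j|\le2\sqrt{\tau_j}$. Undoing the initial rescaling proves Proposition 9. ∎

## 6. From the neck to the tip

We now prove Proposition 3. By Proposition 8, we may assume that $p$ has charts as in Proposition 9. Put $\mu=\frac12-\frac1k$.

Lemmas 6 and 7 hold for every sufficiently small $\lambda$. We now use them with a new $\lambda$ such that $\vartheta=C_0\sqrt\lambda\le\lambda^\mu/4$. This is possible because $\mu<1/2$.

### States along the neck

Suppose $|x(q,t)|\le c_1\tau^{1/k}$. By Proposition 9(3), $q$ lies in the charts at all times between a fixed late time $t_0$ and $t$. Since $E=o(1)$ there, (K1) provides a state at $(q,t_0)$ with $\delta$ uniformly small. Iterate Lemma 6 up to time $t$. Along this iteration $r_i\asymp|t_i|$.

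By (6), near the centre of the chart of a state, with axial coordinate $y$,
$$\rho/r=1+\alpha y+\beta(y^2+2)+O(\omega)\quad\text{in }C^2 .$$
Differentiate this along the curve through $q$ from Proposition 9(2). We obtain
$$r^{-1/2}\partial_x\rho=\pm\alpha+o(\delta)+O(\omega),\qquad\partial_x^2\rho=2\beta+o(\delta)+O(\omega).\tag{21}$$
By Proposition 9(1), the left sides are $O(r^\mu)$ and $O(r^{2\mu})$. Hence $\delta_i\le C(\nu_i+r_i^\mu)$. With (5), this keeps $\delta_i$ small and gives
$$\nu_{i+1}/r_{i+1}^\mu\le\tfrac12\,\nu_i/r_i^\mu+Cr_i^{\mu/2}.$$
So $\omega_i=o(r_i^\mu)$, and then $\beta_i=o(r_i^\mu)$ by (21). These estimates are uniform in $q$.

Now suppose $\xi=x(q,t)$ satisfies $|\xi|=c_1\tau^{1/k}$. Take the last state at or before time $t$. At its time, the coordinate of $q$ is $\xi+O(\sqrt\tau)$. By (4), (21) and Proposition 9(1), this state satisfies
$$\begin{gathered}r\asymp|\xi|^k,\qquad\Theta=(1+o(1))\,c_*\xi^k,\\ \sqrt r\,|\alpha|=(1+o(1))\,k|c_*||\xi|^{k-1},\qquad|\beta|+\omega=o(|\alpha|).\end{gathered}\tag{22}$$
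In (22)–(24), $o(1)$ tends to zero uniformly as $\xi\to0$.

### Three kinds of points

Fix a small $\eta_0>0$, and then a late time $t_1$. Let $N$ be the set $|x|\le c_1|t_1|^{1/k}$ in the chart at time $t_1$. It is a compact connected neighbourhood of $p$.

Say that $q\in N$ *exits* at the first time $t\ge t_1$ with $|x(q,t)|=c_1\tau^{1/k}$. Let $\xi$ be its coordinate at that time. Until it exits, $\rho\asymp\tau$ and $E<\eta_0$. There are three possibilities.

**(i) The point never exits.** Then $x(q,t)\to0$, so $x(q,t)=O(\sqrt\tau)$ by Proposition 9(3). Thus $q$ lies in $\Sigma_I$, in the interior of $N$, and in $B_t(p,C\sqrt\tau)$.

**(ii) It exits with $c_*\xi^k>0$.** By (22) and Lemma 7(b), $q\notin\Sigma$. At all later times $E<\eta_0$ and
$$\rho=(1+o(1))(c_*\xi^k+\tau).\tag{23}$$

**(iii) It exits with $c_*\xi^k<0$.** Continue the iteration from (22). By Lemma 7(a), $\Theta_i=(1+o(1))c_*\xi^k<0$, so the iteration does not reach time $0$. By Lemma 7(c) and (4), $|\alpha_i|$ grows geometrically, and $E(q,\cdot)\asymp|\alpha_i|$ during the $i$-th step.

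Since $\eta_0$ is small, there is a first time $t^*(q)\in(t_1,0)$ with $E=\eta_0$, and Lemma 7(c) applies up to that time. At any time $t$ between the exit and $t^*(q)$, it gives
$$\begin{aligned}|\nabla\rho|&=\big(1+o(1)+O(E^{1/2})\big)\,k|c_*||\xi|^{k-1},\\ \tau&=(1+o(1))\,|c_*||\xi|^k+O\big(|\xi|^{2k-2}E^{-2}\big).\end{aligned}\tag{24}$$
For the second line we used $0<\Theta_i-t\le r_i$ and $r_i\alpha_i^2\asymp|\xi|^{2k-2}$.

At these times $\tau\ge|c_*||\xi|^k/2$, so $\xi\to0$ if $t\to0$. Since $2k-2>k$, we can eliminate $\xi$ from (24). For fixed $\eta\le\eta_0$, at all such points and times with $E=\eta$,
$$|\nabla\rho|^{-2}=\big(1+O(\eta^{1/2})+o(1)\big)\,\mathcal R\,\tau^{-2+2/k},\qquad\mathcal R:=k^{-2}|c_*|^{-2/k}.\tag{25}$$
Here $o(1)\to0$ as $t\to0$.

If $k$ is even and $c_*>0$, there are no points of kind (iii). Then Proposition 9(1) and (23) give $\tau\max_NR\to1$, and Proposition 3 holds. Otherwise $\partial N$ contains points of kind (iii). We assume this from now on.

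### The caps

We claim that $R>R_{\eta_0}$ on $N\times[t_1,0)$, if $t_1$ is late enough. We already know that $\rho\le C|t_1|$ for points of kinds (i) and (ii), and for points of kind (iii) up to time $t^*$.

Suppose $R(q,t)=R_{\eta_0}$ for some $q\in N$, with $t$ the first such time. Then $q$ is of kind (iii) and $t>t^*(q)$. By Lemma 2(1), up to time $t$ each point of kind (iii) has $E>\eta_0$ after its time $t^*$. So $q$ lies in an $\eta_0$-cap $\mathcal K$.

The connected set $N$ contains both $q\in\mathcal K$ and $p\notin\mathcal K$. Hence it contains a point $q'\in\partial\mathcal K$. There $E=\eta_0$, which forces $t=t^*(q')$. Thus
$$R(q,t)\ge C_{\eta_0}^{-1}R(q',t)\ge(CC_{\eta_0}|t_1|)^{-1}>R_{\eta_0}.$$
This contradiction proves the claim.

The same argument now applies to every $q$ of kind (iii) and every $t\ge t^*(q)$. With Lemma 2(2) and (25), it gives
$$E(q,t)\ge\eta_0,\qquad R(q,t)\asymp\tau^{-2+2/k}\qquad(t\ge t^*(q)),\tag{26}$$
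uniformly in $q$. So the points of kind (iii) form $N\cap\Sigma_{II}$, and those of kind (i) form $N\cap\Sigma_I$. This proves property (1) of Proposition 3.

It remains to identify the constant. Fix $\eta<\eta_0$. For late $t$, let $q\in N$ be a point with $\tau R(q,t)$ sufficiently large, depending on $\eta$, and with $E(q,t)\ge\eta$. Then $q$ lies in an $\eta$-cap $\mathcal K$, and as before $\partial\mathcal K$ contains a point $q'\in N$.

Since $\tau R(q',t)$ is large, $q'$ is of kind (iii) and has exited. Since $E(q',t)=\eta<\eta_0$, (26) gives $t<t^*(q')$. So (25) applies at $q'$, and Lemma 2(2) gives
$$\max_{\mathcal K}R=\big(1+o_\eta(1)+o(1)\big)\,\mathcal R\,\tau^{-2+2/k}.\tag{27}$$

Consider the remaining points of $N$. Either $\tau R\le C_\eta$ there, or the point is of kind (iii), has exited, and has $E<\eta$. In the latter case, suppose $\tau R$ is large. Then $r_i\asymp\rho$ is small compared with $\tau$, so $\tau\asymp|\Theta_i|\asymp|\xi|^k$. By the definition of $E$ and (24),
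$$R\le E^2|\nabla\rho|^{-2}\le C\eta^2\tau^{-2+2/k}.$$
Let $t\to0$ and then $\eta\to0$. Together with (27), this gives
$$\limsup_{t\to0}\ \tau^{2-2/k}\max_NR\le\mathcal R .$$

Finally, fix $q\in N\cap\Sigma_{II}$. By (26), estimate (27) applies to its $\eta$-cap at all late times. By Lemma 1, $q$ converges to the tip, so $R(q,t)/\max_{\mathcal K}R\to1$. Hence $\tau^{2-2/k}R(q,t)\to\mathcal R$.

This proves Proposition 3, and with it the Theorem. ∎
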